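\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\zh}{\widehat{\mathbb Z}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hB}{\widehat B}
\newcommand{\hC}{\widehat C}
\newcommand{\gt}{\widehat{\mathrm{GT}}}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\isom}{\stackrel{\sim}{\to}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
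\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\mean}{mean}

\begin{document}

\title{The abstract commensurators of the profinite braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all isomorphisms between open subgroups of a profinite braid group on at least four strings by means of the Grothendieck-Teichm\"uller group. The proof also applies to the profinite mapping class groups of genus at most two, and needs no hypothesis on Dehn twists.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $\hB_n$ for the profinite completion of the braid group on $n\ge4$ strings, and $\hC_n\cong\zh$ for its center. A.~Minamide and H.~Nakamura \cite{MN} proved that
\begin{equation}\label{MN}
\Out(\hB_n)\cong\gt\times(1+n(n-1)\zh)^\times,
\end{equation}
where $\gt$ is the profinite Grothendieck-Teichm\"uller group. Our purpose is to pass from $\hB_n$ to all of its open subgroups.

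The \emph{abstract commensurator} $\Comm(G)$ of a profinite group $G$ is the group of isomorphisms between open subgroups of $G$, two being identified if they agree on some open subgroup. Let $\Gamma_{g,[n]}$ be the mapping class group of the surface $S_{g,n}$ of genus $g$ with $n$ punctures, and $\Gamma_{g,n}$ its pure subgroup. Using the standard action of $\gt$, put
\[
\fG_m:=\hG_{0,[m]}\rtimes\gt .
\]
The group $\hB_n/\hC_n$ is the stabilizer of the last puncture in $\hG_{0,[n+1]}$, so it lies in $\fG_{n+1}$.

\begin{mainthm}
Let $n\ge4$.

{\rm(i)} Conjugation gives an isomorphism $\fG_{n+1}\isom\Comm(\hB_n/\hC_n)$, and
\[
\Comm(\hB_n)\ \cong\ \Bigl(\varinjlim_W\Hom(W,\zh)\Bigr)\rtimes\bigl(\fG_{n+1}\times\mathbb A_f^\times\bigr).
\]
Here $W$ runs over the open subgroups of $\hG_{0,n+1}$, and $\mathbb A_f=\zh\otimes\Q$.

{\rm(ii)} Let $U\subset\hB_n$ be open, with image $\bar U$ in $\hB_n/\hC_n$. Then $\Out(\bar U)=N_{\fG_{n+1}}(\bar U)/\bar U$, and this is an extension of an open subgroup of $\gt$ by a finite group. The map $\Out(U)\to\Out(\bar U)$ has image of finite index. Its kernel is isomorphic to the group of automorphisms of the form $u\mapsto uf(u)$ with $f\in\Hom(U,U\cap\hC_n)$.
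\end{mainthm}

For $U=\hB_n$, the image and the kernel in (ii) are the two factors of \eqref{MN}. Theorem A rests on the genus zero case of the following rigidity theorem.

\begin{mainthm}
Suppose that $g,g'\le2$, $2g+n\ge5$ and $2g'+n'\ge5$. Let $\alpha$ be an isomorphism from an open subgroup of $\hG_{g',n'}$ onto an open subgroup of $\hG_{g,n}$. Then $(g',n')=(g,n)$, and $\alpha$ extends uniquely to an automorphism of $\hG_{g,n}$. In particular, $\Comm(\hG_{g,n})=\Aut(\hG_{g,n})$.
\end{mainthm}

The other infinite groups $\hG_{g,n}$ with $g\le2$ are either virtually free or commensurable with $\hG_{0,5}$ or $\hG_{0,6}$. We prove nothing for $g\ge3$.

The discrete models for these statements are due to Ivanov \cite{Iv} and Korkmaz \cite{Ko} for mapping class groups, and to Leininger-Margalit \cite{LM} for braid groups. In the profinite setting, Boggi-Funar \cite[Theorem B]{BF} determined those isomorphisms between open subgroups of procongruence mapping class groups which are Galois equivariant and preserve the stabilizers of curves. Theorem B has neither hypothesis. For automorphisms of the whole group, the strongest results we know are the following two. The first sharpens a theorem of Harbater-Schneps \cite{HS}.

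\begin{thm}[Hoshi-Minamide-Mochizuki {\cite[Corollary C]{HMM}}]\label{hmm}
For $m\ge5$, the natural map $\gt\times\fS_m\to\Out(\hG_{0,m})$ is bijective. Equivalently, $\Aut(\hG_{0,m})=\fG_m$.
\end{thm}

\begin{thm}[Boggi {\cite[Theorem A]{B4}}]\label{boggi}
Let $3g-3+n>1$ and $(g,n)\neq(1,2)$. Consider the outer automorphisms of the congruence completion of $\Gamma_{g,n}$ which preserve the conjugacy class of the procyclic group generated by a nonseparating Dehn twist. They form a group naturally isomorphic to $\gt\times\fS_n$, where $\fS_n$ acts through $\Gamma_{g,[n]}$.
\end{thm}

See also \cite{LNS} for the action of $\gt$ in higher genus. Whether automorphisms necessarily preserve Dehn twists in positive genus is recorded as an open problem in \cite[\S1]{B4}. In genus one and two, where the congruence completion is the profinite completion, we can remove this hypothesis from Theorem \ref{boggi}. The case of $\hG_{1,2}$ is \cite[Corollary C]{MN}.

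\begin{maincor}
Let $g=1$, $n\ge3$, or $g=2$, $n\ge1$. Every automorphism of $\hG_{g,n}$ preserves the conjugacy class of the procyclic group generated by a nonseparating Dehn twist. Consequently $\Out(\hG_{g,n})\cong\gt\times\fS_n$, and there is an exact sequence
\[
1\longrightarrow\hG_{g,[n]}\longrightarrow\Comm(\hG_{g,n})\longrightarrow\gt\longrightarrow1 .
\]
\end{maincor}

The preprint \cite{B4} is used only for the last sentence of this corollary.

The main difficulty is to recognize the kernels of the maps forgetting a puncture inside an arbitrary open subgroup. For configuration space groups themselves this was done in \cite{MT} and \cite{HMM}. Our method is different. In \S3 we treat $\hG_{0,5}$ by playing the Hodge index theorem on covers of $\overline{\mathcal M}_{0,5}$ against the pentagons of the curve graph. In \S4 we apply the outcome to the five-holed spheres in a general surface. The theorems are deduced in \S5.

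\section{Generalities on profinite mapping class groups}

We fix a prime $p$. Subgroups of profinite groups are closed, homomorphisms are continuous, and $\la\ \ra$ denotes topological generation. The group $\Comm(G)$ acts on the commensurability classes $[H]$ of subgroups $H\subset G$. For an isomorphism $\alpha:U\isom V$ of open subgroups and $x\in U$, we have $\alpha\Inn(x)\alpha^{-1}=\Inn(\alpha(x))$ in $\Comm(G)$. Hence, if $G\to\Comm(G)$ is injective, $\alpha$ extends to an automorphism of $G$ exactly when it normalizes the image of $G$, and the extension is unique.

A \emph{surface group} is the profinite completion of the fundamental group of a hyperbolic surface $S_{g,n}$, closed or not. It is torsion-free, and its open subgroups are surface groups. The following properties are known; we include short proofs.

\begin{lem}\label{surface}
Let $\Pi$ be a surface group.

{\rm(i)} The fixed subgroup of an automorphism $t\ne1$ of $\Pi$ has infinite index and $\cd_p\le1$.

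{\rm(ii)} A nontrivial normal subgroup of $\Pi$ contains a copy of $\Z_p$ and has trivial centralizer. If it is topologically finitely generated, it is open.

{\rm(iii)} A pro-$p$ subgroup of $\Pi$ with nontrivial center is isomorphic to $\Z_p$.
\end{lem}

\begin{proof}
Let $\Pi'\subset\Pi$ be open and characteristic, and put $H=H_1(\Pi',\Z_p)$. By the Chevalley-Weil formula, $H\otimes\Q$ contains the regular representation of $\Pi/\Pi'$.

(i) Suppose that the index of the fixed subgroup is not divisible by $p^\infty$. Then $t$ acts trivially on $H$, hence on $\Pi/\Pi'$, for every $\Pi'$. This contradicts $t\neq1$. Restriction between open subgroups acts on $H^2(-,\F_p)$ as multiplication by the index. So $H^2(-,\F_p)$ vanishes on a Sylow $p$-subgroup of the fixed subgroup.

(ii) Let $R$ be normal, $1\ne r\in R$, and take $\Pi'\not\ni r$. The image of $R\cap\Pi'$ in $H$ contains $(r-1)H\ne0$, so $R$ contains $\Z_p$. If $z$ centralizes $R$, then $(z-1)(r-1)=0$ in the group ring of $\Pi/\Pi'$. So $z\in\Pi'$ for all such $\Pi'$, and $z=1$. The last assertion is \cite[Theorem 1.5]{MT}.

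(iii) By (i), applied to an inner automorphism, such a subgroup is free pro-$p$.
\end{proof}

From now on $g\le2$. Put $S=S_{g,n}$, $G=\hG_{g,n}$ and $G^+=\hG_{g,[n]}$. A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves. We write $\tau_\gamma$ for the Dehn twist about $\gamma$, and $t_\gamma\in\la\tau_\gamma\ra$ for its pro-$p$ component. For a multicurve $\sigma$, put $T_\sigma=\la t_\gamma\mid\gamma\in\sigma\ra$. The \emph{holes} of a component of $S\setminus\sigma$ are the punctures of $S$ and the sides of curves of $\sigma$ which it contains. We use the following facts.

\begin{enumerate}
\item[(G1)] Let $n\ge1$ and $2g+n\ge4$. Forgetting the $i$-th puncture gives an exact sequence $1\to N_i\to G\to\hG_{g,n-1}\to1$, where the \emph{fiber subgroup} $N_i$ is the surface group of $S_{g,n-1}$. Conjugation $G\to\Aut(N_i)$ is injective. This is the congruence subgroup property in genus $\le2$ (\cite{A}, \cite{B1}, \cite{B3}).
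\item[(G2)] Let $D_\sigma\subset G$ be the closure of the group of mapping classes preserving each curve of $\sigma$ with its orientation. There is a central extension
\[
1\to\textstyle\prod_{\gamma\in\sigma}\la\tau_\gamma\ra\cong\zh^\sigma\to D_\sigma\to\prod_Y\hG(Y)\to1,
\]
where $Y$ runs over the components of $S\setminus\sigma$ and $\Gamma(Y)$ is the pure mapping class group. This is \cite[Theorem 4.5]{B2}, \cite[Theorem 4.10]{BF}, combined with the congruence subgroup property.
\item[(G3)] The group $\Gamma_{1,2}$ is isomorphic to the stabilizer of the fifth puncture in $\Gamma_{0,[5]}$, and its fiber subgroups become commensurable with $N_5$. The quotient of $\Gamma_{2,0}$ by the hyperelliptic involution is $\Gamma_{0,[6]}$. In both cases nonseparating twists correspond to half twists (cf.\ \cite[\S9.4]{FM}, \cite[\S3]{MN}).
\end{enumerate}

\begin{lem}\label{slim}
In the situation of {\rm(G1)}, every open subgroup of $N_i$ has trivial centralizer in $G$. If $2g+n\ge5$, then the classes $[N_i]$ are distinct and $G^+\to\Comm(G)$ is injective.
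\end{lem}

\begin{proof}
The first assertion follows from (G1) and Lemma \ref{surface} (i). If $2g+n\ge5$ and $i\ne j$, then $N_i$ has infinite image in $G/N_j$. So an element of $G^+$ centralizing an open subgroup fixes every puncture, and is trivial by the first assertion.
\end{proof}

\begin{lem}\label{small}
Let $e=3g-3+n\ge1$. Every sufficiently small open subgroup $Q\subset G$ has the following properties.

{\rm(i)} Nontrivial normal subgroups of $Q$ have trivial centralizer in $Q$.

{\rm(ii)} $Q$ is torsion-free and does not contain $\Z_p^{e+1}$.

{\rm(iii)} If $A\cong\Z_p^{e-1}$ is central in a pro-$p$ subgroup $Z\subset Q$, then $Z/A$ has an open free pro-$p$ subgroup.
\end{lem}

\begin{proof}
A small open subgroup of $\hG_{1,1}$ or $\hG_{2,0}$ is isomorphic to one of $\hG_{0,4}$ or $\hG_{0,6}$ respectively. So we may assume that (G1) applies.

(i) A nontrivial normal subgroup $R$ contains $[R,N_n\cap Q]$, so it meets $N_n$ nontrivially by Lemma \ref{slim}. If the centralizer of $R$ were nontrivial, it would do so too, contrary to Lemma \ref{surface} (ii).

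(ii) Forgetting punctures repeatedly, and passing from $\hG_{1,1}$ or $\hG_{2,0}$ to genus zero as above, we obtain a normal series of $Q$ whose $e$ layers are surface groups. Now apply Lemma \ref{surface} (iii).

(iii) Let $A_j\subset Z_j$ be the induced layers of $A\subset Z$. Exactly $e-1$ of the $A_j$ are nontrivial, and for these $Z_j/A_j$ is finite by Lemma \ref{surface} (iii). It suffices to see that the remaining $Z_j$ is free. Every layer of $Q$ is free, except the one in $\ker(\hG_{2,1}\to\hG_{2,0})$ when $g=2$. If $Z_j$ lies in that layer, then $A$ has nontrivial image in $\hG_{2,0}$. Thus $Z_j$ is centralized by a nontrivial element of $\hG_{2,1}$, and it is free by (G1) and Lemma \ref{surface} (i).
\end{proof}

In the situation of (G1), put $\bar S=S_{g,n-1}$, $N=N_n$ and $\bar G=G/N$. A nonempty multicurve $\sigma$ on $\bar S$ splits $N$ as a graph of profinite groups. Let $\cT_\sigma$ be the associated profinite tree. Its vertex stabilizers $N_v$ are the conjugates of the surface groups of the components of $\bar S\setminus\sigma$. Its edge stabilizers are the conjugates of the procyclic groups of the curves of $\sigma$. We recall three facts.

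\begin{enumerate}
\item[(T1)] If $v\ne w$, then $N_v\cap N_w$ lies in an edge stabilizer \cite[\S4.1]{R}. So a nonabelian subgroup fixes at most one vertex, $N_v$ is its own normalizer in $N$, and open subgroups of $N_v$ have trivial centralizer in $N$.
\item[(T2)] The quotient of a profinite tree by a group generated by vertex stabilizers is a profinite tree. A finite group acting on a profinite tree fixes a vertex \cite[\S4.1]{R}.
\item[(T3)] Let $c\ne c'$ each be a curve of $\sigma$ or a puncture of $\bar S$. No open subgroup of the procyclic group of $c$ is conjugate into that of $c'$ \cite[Proposition 1.2]{Mo}.
\end{enumerate}

Put $\tau_\sigma=\prod_{c\in\sigma}\tau_c\in\bar G$. For every vertex $v$ there is a lift $\tau_v\in G$ of $\tau_\sigma$ which centralizes $N_v$: place the base point in the corresponding component, and conjugate. The following converse, and its proof by positivity, belong to the combinatorial anabelian geometry of Mochizuki and Hoshi (cf.\ \cite{Mo}, \cite[\S1]{HM2}).

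\begin{lem}\label{vertex}
If $t\in G$ lifts $\tau_\sigma^m$ for an integer $m>0$, then the centralizer $Z$ of $t$ in $N$ fixes a vertex of $\cT_\sigma$.
\end{lem}

\begin{proof}
Let $N'\subset N$ be open and $S'\to\bar S$ the corresponding cover. Let $\sigma'$ be the preimage of $\sigma$, and $X'=N'\backslash\cT_\sigma$ its dual graph. Choose a discrete lift $\tau_v$ as above. For sufficiently divisible $l$ we have $t^l\in N'\tau_v^{ml}$, and $t^l$ acts on $H_1(S',\zh)$ by
\[
y\longmapsto y+\sum_{c\in\sigma'}k_c\,(y\cdot c)\,[c]\qquad(k_c\in\Z_{>0}).
\]
If an integral class $y$ is fixed, then $\sum k_c(y\cdot c)^2=0$, so $y\cdot c=0$ for all $c$. Since $\zh$ is flat over $\Z$, this conclusion also holds for fixed classes in $H_1(S',\zh)$. Hence $Z\cap N'$ has trivial image in $H_1(X',\zh)$.

Applying this to the covers of $S'$ induced by the finite covers of $X'$, we see that $Z\cap N'$ lies in the kernel $R$ of $N'\to\widehat\pi_1(X')$. This kernel is generated by vertex stabilizers. If $N'$ is normal, $Z$ acts on $R\backslash\cT_\sigma$ through a finite group, so it fixes a vertex of $X'$ by (T2). The lemma follows by compactness.
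\end{proof}

\section{Special case $\hG_{0,5}$}

In this section $\Gamma=\Gamma_{0,5}$, $\Gamma^+=\Gamma_{0,[5]}$ and $G=\hG_{0,5}$. Each curve surrounds a pair of punctures, which we call its \emph{type}. Two distinct disjoint curves are \emph{neighbors} and form an \emph{edge} of the curve graph. We shall prove two propositions.

\begin{prop}\label{key}
Let $E\subset G$ be open and $K\subset E$ normal. Suppose that $K$ and some open subgroup of $E/K$ have $\cd_p\le1$. Then there is a puncture $b$ with the following property. For every edge $\{\gamma,\delta\}$, the group $K\cap\la t_\gamma,t_\delta\ra$ is a nontrivial subgroup of
\[
\la t_\gamma\ra,\qquad\la t_\delta\ra,\qquad\text{or}\qquad\la t_\gamma t_\delta^{-1}\ra,
\]
according as $b$ belongs to the type of $\gamma$, to the type of $\delta$, or to neither.
\end{prop}

An \emph{inertia group of type $\{i,j\}$} is a $G$-conjugate of $I_\gamma=\la\tau_\gamma\ra$, with $\gamma$ of type $\{i,j\}$.

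\begin{prop}\label{five}
Let $\alpha:U\isom V$ be an isomorphism of open subgroups of $G$ which fixes every $[N_i]$. Let $\alpha_i\in\Comm(G/N_i)$ be the induced elements.

{\rm(i)} For each inertia group $I$ there is an inertia group $I'$ of the same type with $\alpha(I\cap U)=I'\cap V$.

{\rm(ii)} If $\alpha_5$ is conjugation by an element of $G/N_5$, then $\alpha$ is conjugation by an element of $G$.

{\rm(iii)} In any case, $\alpha$ extends to an automorphism of $G$.
\end{prop}

We use these standard features of the curve graph.

\begin{enumerate}
\item[(C1)] $\Gamma^+$ is transitive on curves and on ordered edges. The neighbors of $\gamma$ are the vertices of a Farey tessellation, on which the stabilizer $\Gamma^+_\gamma$ acts as $\mathrm{PSL}_2(\Z)$. They form three $\Gamma_\gamma$-orbits, distinguished by type. The vertices of a Farey triangle have distinct types, and in a suitable order they satisfy the lantern relation $\tau_{\delta_1}\tau_{\delta_2}\tau_{\delta_3}=\tau_\gamma$.
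\item[(C2)] Place the punctures on a circle. The curves around the five arcs form a $5$-cycle, and their twists give a basis of $\Gamma^{\rm ab}\cong\Z^5$. The $\Gamma^+$-translates of this cycle are called \emph{pentagons}. A curve together with two Farey-adjacent neighbors lies in a pentagon.
\item[(C3)] Any two pentagons are joined by a chain of pentagons in which consecutive members share an edge. Indeed, the half twists about the five arcs generate $\Gamma^+$, and each of them fixes an edge of the cycle.
\end{enumerate}

Let $\Gamma'\subset\Gamma$ be of finite index and normal in $\Gamma^+$. A $\Gamma'$-invariant function on curves, or on ordered edges, has a mean value, obtained by averaging over $\Gamma^+/\Gamma'$. For such a function $f$ on curves, let $Af(\gamma)$ be its mean on the neighbors of $\gamma$, obtained by averaging over $\Gamma^+_\gamma/\Gamma'_\gamma$. On the finite-dimensional space of real $\Gamma'$-invariant functions on curves, define the symmetric form
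\[
q(f,f')=\mean\bigl(f\cdot(3Af'-f')\bigr)
=3\mean_{(\gamma,\delta)}\bigl(f(\gamma)f'(\delta)\bigr)-\mean(ff'),
\]
where $(\gamma,\delta)$ runs over ordered edges.

\begin{lem}\label{hodge}
The form $q$ has at most one positive eigenvalue.
\end{lem}

\begin{proof}
The boundary of $\overline{\mathcal M}_{0,5}$ consists of ten $(-1)$-curves, one for each type, crossing transversally at fifteen nodes. Let $\pi:X\to\overline{\mathcal M}_{0,5}$ be the normalization in the Galois cover of $\mathcal M_{0,5}$ defined by $\Gamma'$, and let $k$ be its degree. Then $X$ is a projective surface with quotient singularities. Its boundary components correspond to the $\Gamma'$-orbits of curves, say $\nu$ in number. The points over the nodes correspond to the $\Gamma'$-orbits of edges, say $\mu$ in number. Since $\pi$ is locally toric, components of the same type are disjoint, and each point over a node lies on exactly two components.

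Let $L_\gamma$ be the component attached to $\gamma$, multiplied by its ramification index. The $L_\gamma$ of one type add up to the pull-back of a $(-1)$-curve. By the projection formula and symmetry, $L_\gamma^2=-10k/\nu$, and each point over a node contributes $15k/\mu$ to the intersection number of the two divisors $L_\gamma$, $L_\delta$ through it. For $L_f=\sum_{\gamma\bmod\Gamma'}f(\gamma)L_\gamma$ we obtain $L_f\cdot L_{f'}=10k\,q(f,f')$. Now apply the Hodge index theorem on a resolution of $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Shrinking $E$ while keeping $K$, we may assume that $F=E/K$ has $\cd_p\le1$. The pro-$p$ subgroups of $K$ and $F$ are then free. So $K\cap\la t_\gamma,t_\delta\ra\cong\Z_p$ for every edge. Call $\gamma$ \emph{horizontal} if $K\cap\la t_\gamma\ra\ne1$, equivalently if $E\cap\la t_\gamma\ra\subset K$, and \emph{vertical} otherwise. No two horizontal curves are neighbors. Let $\cV$ be the subgraph spanned by the vertical curves.

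\smallskip
\emph{Step 1. After shrinking $E$, there is a surjection $\rho:E\to\Phi$ onto a nonabelian free pro-$p$ group which kills $K$ and is injective on $E\cap\la t_\gamma\ra$ for every vertical $\gamma$.}

The maximal pro-$p$ quotient $F'(p)$ of every open $F'\subset F$ is free. Let $x\ne1$ be a pro-$p$ element of $F$. Since $H^1(\la x\ra,\F_p)=\varinjlim_{F'\ni x}H^1(F',\F_p)$, the group $\la x\ra$ injects into some $F'(p)$. Then $\la x\ra\cap F''$ injects into $F''(p)$ for every open $F''\subset F'$. There are finitely many $(E\cap\Gamma)$-orbits of curves. So there is an open normal $F_0\subset F$ such that the required injectivity holds in $F'(p)$ for every open $F'\subset F_0$.

Suppose that all these $F'(p)$ are abelian. Then a Sylow $p$-subgroup of $F_0$ is procyclic and maps isomorphically onto $F_0(p)\cong\Z_p$. Hence the preimage $E_0\subset E$ of $F_0$ is an extension of $\Z_p$ by a group $K_0$ with $\cd_pK_0\le1$. Put $H=H^1(K_0,\F_p)$. The Hochschild-Serre spectral sequence gives
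\[
\chi(E_0,\F_p)=\dim H_{\Z_p}-\dim H^{\Z_p}\le0 .
\]
The inequality holds because $H$ is a union of finite modules, for which invariants and coinvariants have equal dimension. On the other hand $\Gamma$ is good in the sense of Serre \cite[I, \S2.6]{S}, being an extension of finitely generated free groups. So $\chi(E_0,\F_p)=2[G:E_0]>0$, a contradiction. We replace $E$ by the preimage of an $F'$ for which $\Phi=F'(p)$ is nonabelian.

\smallskip
\emph{Step 2. Each component of $\cV$ carries a solution of $3Af=f$.}

Let $\Phi'$ be the Frattini subgroup of $\Phi$. Choose $\Gamma'$ as above inside $\rho^{-1}(\Phi')$, and $m>0$ with $\tau_\gamma^m\in\Gamma'$ for all $\gamma$. In $\Phi$, the normalizer of a nontrivial procyclic subgroup is procyclic. So for a component $C$ of $\cV$, the elements $\rho(\tau_\gamma^m)$, $\gamma\in C$, lie in one maximal procyclic subgroup $Z_C$, and $\rho$ maps the stabilizer of $C$ in $E\cap\Gamma$ into $Z_C$. Since $\rho(E\cap\Gamma)$ is dense and $\Phi'Z_C\ne\Phi$, the group $\Gamma'$ is not transitive on the components. Thus
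\[
\cV=\cV_1\sqcup\dots\sqcup\cV_r,\qquad r\ge2,
\]
where each $\cV_j=\Gamma'C_j$ is the union of an orbit of components.

Identify $Z_{C_j}$ with $\Z_p$. The function $\gamma\mapsto\rho(\tau^m_\gamma)$ on $C_j$ extends to a $\Gamma'$-invariant function $a_j$ with support $\cV_j$. We claim that
\begin{equation}\label{eigen}
3Aa_j=a_j\quad\text{on }\cV_j .
\end{equation}
For $\gamma\in C_j$, the homomorphism $\rho:\Gamma'_\gamma\to\Z_p$ sends $\tau_\delta^m$ to $a_j(\delta)$ for every neighbor $\delta$, horizontal or not. The average of its $\Gamma_\gamma$-conjugates extends, by transfer, to a homomorphism $\Gamma_\gamma\to\Q_p$. Applying this to the lantern relation shows that $a_j(\gamma)$ is the sum of the means of $a_j$ over the three types of neighbors. This is \eqref{eigen}.

\smallskip
\emph{Step 3. The form $q$ is negative semidefinite on functions supported in $\cV$.}

The argument is modeled on Zariski's lemma for fibered surfaces. The linear system \eqref{eigen} has rational coefficients, so it has a nonzero real solution $f_j$ supported in $\cV_j$. Then $q(|f_j|,|f_j|)\ge q(f_j,f_j)=0$. Functions supported in different $\cV_j$ are orthogonal. Suppose that $f$ is supported in $\cV_i$ and $q(f,f)>0$, and take $j\ne i$. By Lemma \ref{hodge}, $q$ is negative semidefinite on $f^\perp$, which contains $|f_j|$. So $|f_j|$ lies in the radical of $q$. But $q(|f_j|,1)=2\mean|f_j|>0$, a contradiction.

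\smallskip
\emph{Step 4. Counting in pentagons.}

Let $u$ be the characteristic function of $\cV$, and $h=1-\mean(u)$ the density of horizontal curves. A pentagon contains at most two horizontal curves, so $h\le2/5$. An edge contains at most one, so
\[
q(u,u)=3(1-2h)-(1-h)=2-5h\ge0 .
\]
By Step 3, equality holds. Hence every pentagon contains exactly two horizontal curves. Moreover $u$ is orthogonal to all functions supported in $\cV$, that is,
\begin{equation}\label{third}
3Au=1\quad\text{on }\cV .
\end{equation}
Now \eqref{eigen} says that the value at a vertical curve is an average, with positive weights, of the values at its vertical neighbors. By the maximum principle, every rational solution is constant on $\cV_j$. The same then holds for solutions over $\Q_p$. Thus $\rho(\tau_\gamma^m)=\rho(\tau_\delta^m)\ne1$ for every edge of $\cV$, and for these edges $K\cap\la t_\gamma,t_\delta\ra\subset\la t_\gamma t_\delta^{-1}\ra$.

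\smallskip
\emph{Step 5. The puncture $b$.}

It remains to find $b$ such that a curve is horizontal exactly when its type contains $b$. In a pentagon $\mathcal P$, the two horizontal curves are not neighbors, so they are the two whose types contain a certain puncture $b(\mathcal P)$.

Let $\gamma$ be vertical. Two Farey-adjacent neighbors of $\gamma$ cannot both be vertical: otherwise the two horizontal curves of a pentagon through these three curves would be neighbors. By \eqref{third}, every Farey triangle therefore has exactly one vertical vertex. Passing from a triangle to an adjacent one does not change the type of that vertex. So there is a puncture $b(\gamma)$, outside the type of $\gamma$, such that a neighbor of $\gamma$ is horizontal exactly when its type contains $b(\gamma)$. If $\gamma\in\mathcal P$, inspection of its two neighbors in $\mathcal P$ gives $b(\gamma)=b(\mathcal P)$. Every edge contains a vertical curve, so $b(\mathcal P)$ is constant by (C3).
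\end{proof}

\begin{proof}[Proof of Proposition \ref{five}]
As $G/N_i$ is torsion-free, $\alpha(N_i\cap U)=N_i\cap V$. Write $N_i=\la x_1,\dots,x_4\mid x_1x_2x_3x_4=1\ra$. The inertia groups whose type contains $i$ are the $N_i$-conjugates of the $\la x_k\ra$. The other inertia groups map isomorphically onto free factors of $G/N_i$. A free factor of a free profinite group contains the centralizer of each of its nontrivial elements \cite[Theorem 9.1.12]{RZ}.

Let $I$ have type $\{i,j\}$ and put $D_I=Z_G(I)$. The stabilizer of a curve of type $\{i,j\}$ surjects onto $\Gamma_{0,4}$ when $i$ or $j$ is forgotten. It follows that $D_I=Z_G(x)$ for all $1\neq x\in I$, and that $D_I/I$ maps isomorphically onto both $G/N_i$ and $G/N_j$. We obtain isomorphisms
\begin{equation}\label{theta}
\theta_I:G/N_i\isom G/N_j,\qquad\theta_{yIy^{-1}}=\Inn(y)\,\theta_I\Inn(y)^{-1}\quad(y\in G).
\end{equation}
In particular, any two $\theta_I$ of the same type differ by an inner automorphism.

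(i) Let $1\neq x\in I\cap U$. The centralizer of $\alpha(x)\in N_i$ has open image in $G/N_i$. By Lemma \ref{vertex}, $\alpha(x)$ is conjugate into $\la x_1,x_2\ra$ or $\la x_3,x_4\ra$, and also into $\la x_2,x_3\ra$ or $\la x_4,x_1\ra$. In each case the two groups have the form $\la a,b\ra$ and $\la b,c\ra$ for a basis $a,b,c$ chosen among the $x_k$. Applying the retraction which kills $c$, we see that $\alpha(x)$ is conjugate into $\la b\ra$. So $\alpha(x)$ lies in an inertia group $I'$, whose type is $\{i,j\}$ because $\alpha(x)\in N_i\cap N_j$. Taking centralizers in $N_i$ proves (i). Taking centralizers in $G$ gives $\alpha(D_I\cap U)=D_{I'}\cap V$, whence
\begin{equation}\label{commute}
\alpha_j\,\theta_I=\theta_{I'}\,\alpha_i\quad\text{on an open subgroup of }G/N_i .
\end{equation}

(ii) We argue around a pentagon, in the spirit of \cite{N} and \cite{HS}. By \eqref{commute}, every $\alpha_i$ is inner. For a curve $\gamma$ of type $\{i,j\}$, let $X_\gamma$ be the set of $y\in G$ such that $\alpha=\Inn(y)$ on an open subgroup of $D_{I_\gamma}$.

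This set is nonempty. Indeed, by (i) we can choose $y$ so that $\alpha'=\Inn(y)^{-1}\alpha$ maps $D_{I_\gamma}\cap U$ into $D_{I_\gamma}$. After multiplying $y$ by an element of $D_{I_\gamma}$, we also have $\alpha'_i=1$. Then $z^{-1}\alpha'(z)\in I_\gamma$ for $z$ in an open subgroup of $D_{I_\gamma}$. Take $k\ne i,j$. The group $I_\gamma$ injects into $(G/N_k)^{\rm ab}$, and $\alpha'_k$ is inner. Hence $y\in X_\gamma$. Since open subgroups of $G/N_i$ have trivial centralizer, $X_\gamma=yI_\gamma$.

Let $\{\gamma,\delta\}$ be an edge. Projection to $G/N_i$ shows that $D_{I_\gamma}\cap D_{I_\delta}=I_\gamma\times I_\delta$. For $y\in X_\gamma$ and $y'\in X_\delta$, the element $y^{-1}y'$ centralizes powers of $\tau_\gamma$ and $\tau_\delta$, so it lies in $I_\gamma\times I_\delta$. Therefore $X_\gamma\cap X_\delta$ consists of a single element $y_{\gamma\delta}$. Around a pentagon $\gamma_1,\dots,\gamma_5$, the five elements
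\[
y_{\gamma_{k-1}\gamma_k}^{-1}\,y_{\gamma_k\gamma_{k+1}}\in I_{\gamma_k}\qquad(k\in\Z/5\Z)
\]
have product $1$. Abelianizing and using (C2), we find that all five are trivial. By (C3), one element lies in all the $X_\gamma$, and we may assume that it is $1$.

Now $\alpha$ fixes a positive power of every Dehn twist. For $w\in U\cap\Gamma$, apply this to $\tau_\gamma$ and to $w\tau_\gamma w^{-1}$. We find that $w^{-1}\alpha(w)$ centralizes a power of every $\tau_\gamma$, hence every $\tau_\gamma$. As $G$ is center-free, $\alpha(w)=w$. By density, $\alpha$ is the identity.

(iii) Take $(i,j)=(5,4)$. The group $N_4$ surjects onto $G/N_5$. So by \eqref{theta}, the inner automorphisms of $G/N_5$ are precisely the maps $\theta_J^{-1}\theta_I$, with $I,J$ of type $\{4,5\}$. By \eqref{commute},
\[
\alpha_5\,\theta_J^{-1}\theta_I\,\alpha_5^{-1}=\theta_{J'}^{-1}\theta_{I'} .
\]
Thus (ii) applies to $\alpha\Inn(y)\alpha^{-1}$ for every $y\in G$. The same is true for $\alpha^{-1}$, so $\alpha$ normalizes $G$ in $\Comm(G)$.
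\end{proof}

\section{Fiber subgroups}

We return to $S=S_{g,n}$ and $G=\hG_{g,n}$. This section is devoted to the following statement.

\begin{prop}\label{fiber}
Let $\alpha:U\isom V\subset G$ be as in Theorem B. Then $(g',n')=(g,n)$, and $\alpha$ permutes the classes $[N_1],\dots,[N_n]$.
\end{prop}

As in Ivanov's work, we begin with abelian subgroups of maximal rank. Put $d=3g-3+n$. A pants decomposition $P$ gives $T_P\cong\Z_p^d$ by (G2). So Lemma \ref{small} (ii) shows that $3g'-3+n'=d$. Fix a fiber subgroup $N'$ of $\hG_{g',n'}$ and put
\[
M=\alpha(N'\cap U),\qquad Q=V/M .
\]
Then $M$ is a surface group with trivial centralizer in $V$. After shrinking $U$, the group $Q$ satisfies Lemma \ref{small} with $e=d-1$.

For every pants decomposition $P$, Lemmas \ref{surface} (iii) and \ref{small} (ii) give $M\cap T_P\cong\Z_p$. Write a generator as $\prod_{\gamma\in P}t_\gamma^{e_\gamma}$. We call $\{\gamma\mid e_\gamma\ne0\}$ the \emph{circuit} of $P$, and the $e_\gamma$ its \emph{exponents}. Any pants decomposition which contains this circuit has the same circuit. Two curves of $P$ are \emph{adjacent} if they border a common pair of pants. A curve of $P$ is a \emph{loop} if it has the same pair of pants on both sides.

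Suppose that $\sigma$ is a multicurve with $d-2$ members and $M\cap T_\sigma=1$. Let $E_\sigma\supset K_\sigma$ be the images of $V\cap D_\sigma$ and $M\cap D_\sigma$ in the product $\prod_Y\hG(Y)$ of (G2). Thus $E_\sigma$ is open and $K_\sigma$ is normal in it.

\begin{lem}\label{local}
The group $K_\sigma$ and some open subgroup of $E_\sigma/K_\sigma$ have $\cd_p\le1$.
\end{lem}

\begin{proof}
If $\sigma=\emptyset$, then $(g',n')=(0,5)$ and $M$ is free. Otherwise $M\cap D_\sigma$ is centralized by $V\cap T_\sigma\neq1$, and Lemma \ref{surface} (i) applies. In both cases $\cd_p(M\cap D_\sigma)\le1$. The kernel of $M\cap D_\sigma\to K_\sigma$ has order prime to $p$, so $\cd_pK_\sigma\le1$.

Let $Z$ be a Sylow $p$-subgroup of the image of $V\cap D_\sigma$ in $Q$. It contains the image $A\cong\Z_p^{d-2}$ of $V\cap T_\sigma$ as a central subgroup, and $Z/A$ is a Sylow $p$-subgroup of $E_\sigma/K_\sigma$. Apply Lemma \ref{small} (iii).
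\end{proof}

\begin{lem}\label{circuit}
Let $\gamma\ne\delta$ belong to the circuit of $P$.

{\rm(i)} The curves $\gamma$ and $\delta$ are adjacent.

{\rm(ii)} If neither is a loop, then $e_\gamma=-e_\delta$. Hence a circuit contains at most two curves which are not loops.
\end{lem}

\begin{proof}
Put $\sigma=P\setminus\{\gamma,\delta\}$. Then $M\cap T_\sigma=1$ and $t_\gamma^{e_\gamma}t_\delta^{e_\delta}\in K_\sigma$.

(i) Otherwise $\gamma$ and $\delta$ lie in different components $Y_1,Y_2$ of $S\setminus\sigma$, each of type $(0,4)$ or $(1,1)$. Choose open free subgroups $F_k\subset\hG(Y_k)$ with $F_1\times F_2\subset E_\sigma$. Taking commutators of a power of $t_\gamma^{e_\gamma}t_\delta^{e_\delta}$ with $F_k$, we find $K_\sigma\cap F_k\ne1$ for $k=1,2$. By Lemma \ref{surface} (ii), $K_\sigma$ contains $\Z_p^2$. This contradicts Lemma \ref{local}.

(ii) The component of $S\setminus\sigma$ containing $\gamma$ and $\delta$ has type $(0,5)$ or $(1,2)$. In the first case, apply Proposition \ref{key}. In the second case, both curves are nonseparating in that component. By (G3), $\tau_\gamma^2$ and $\tau_\delta^2$ become the twists about the curves of an edge in $\hG_{0,5}\subset\hG_{1,2}$. Apply Proposition \ref{key} to the intersections of $E_\sigma$ and $K_\sigma$ with $\hG_{0,5}$.
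\end{proof}

For a puncture $i$ of $S$, an \emph{$i$-annulus} is a pair of curves $\{\gamma,\delta\}$ bounding an annulus whose only puncture is $i$. It is \emph{good} if $M\cap\la t_\gamma t_\delta^{-1}\ra\ne1$. A \emph{five-holed sphere} is a component $Y\cong S_{0,5}$ of $S\setminus\sigma$ for a multicurve $\sigma$, which we always enlarge so that it has $d-2$ members. An $i$-annulus is \emph{inside} $Y$ if both of its curves are nonperipheral curves of $Y$.

\begin{lem}\label{annulus}
Let $Y\subset S\setminus\sigma$ be a five-holed sphere.

{\rm(i)} If $M\cap T_\sigma=1$, then $Y$ contains a puncture $i$ of $S$ such that all $i$-annuli inside $Y$ are good.

{\rm(ii)} For any puncture $i$, if one $i$-annulus inside $Y$ is good, then all of them are.
\end{lem}

\begin{proof}
(i) Proposition \ref{key}, applied to $K_\sigma\subset E_\sigma$, singles out a hole $b$ of $Y$. Let $\gamma,\delta$ be any two curves of $Y$ which bound a pair of pants $Y_0$ together with $b$. Write $Y=Y_1\cup_\gamma Y_0\cup_\delta Y_2$. The circuit of $\sigma\cup\{\gamma,\delta\}$ contains $\gamma$ and $\delta$, with opposite exponents. A third member would be adjacent to both, so it would either have $b$ as a side or join $Y_1$ to $Y_2$. It would not be a loop, contrary to Lemma \ref{circuit} (ii). Hence the circuit is $\{\gamma,\delta\}$.

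It remains to show that $b$ is a puncture of $S$. Suppose it is a side of $c\in\sigma$. Glue the two pairs of pants bordering $c$ along $c$. In the resulting four-holed sphere, replace $c$ by a curve separating the holes which are sides of $\gamma$ from those which are sides of $\delta$. The new pants decomposition still has circuit $\{\gamma,\delta\}$, but these curves are no longer adjacent. This contradicts Lemma \ref{circuit} (i).

(ii) A good $i$-annulus $\{\gamma,\delta\}$ inside $Y$ is the circuit of $\sigma\cup\{\gamma,\delta\}$. So $M\cap T_\sigma=1$, and the hole $b$ above must be $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fiber}]
Choose a pants decomposition $P$ without loops: as its dual graph take a tree, a cycle or a subdivided theta graph. This graph has $2g-2+n\ge3$ vertices. So, given $\gamma$ in the circuit, some $\delta\in P$ joins an end of $\gamma$ to a third vertex. Lemma \ref{annulus} (i), applied to $P\setminus\{\gamma,\delta\}$, yields a puncture $i$ and a good $i$-annulus $\mathcal A$. Let $c$ be the core of $\mathcal A$ in $\bar S=S\cup\{i\}$, drawn through $i$.

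We may assume that $c$ is separating. If it is not, cut $\bar S$ along $c$, and when $g=2$ along one more curve $c'$, to obtain a sphere with at least four holes. Let $h_1,h_2$ be two punctures if $g=1$, and the two sides of $c'$ if $g=2$. In this sphere choose disjoint pairs of pants, one containing $h_1$ and one side of $c$, the other containing $h_2$ and the other side. Together with $\mathcal A$ they form a five-holed sphere. Inside it there is an $i$-annulus one of whose curves surrounds $h_1$ and $h_2$. That annulus has separating core, and it is good by Lemma \ref{annulus} (ii).

Write $\mathcal A=\{\gamma,\delta\}$, and let $\pi=\pi_1(\bar S,i)\subset N_i$ act by point pushing. The group $\pi$ is generated by simple loops $u$, each lying in a pair of pants attached to one side of $c$. Adding a pair of pants on the other side, we see that $\mathcal A$ and $u\mathcal A$ are inside a common five-holed sphere. The same then holds for $w\mathcal A$ and $wu\mathcal A$, for all $w\in\pi$. By Lemma \ref{annulus} (ii) and induction on word length, every $w\mathcal A$ is good.

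For curves $\epsilon,\epsilon'$, write $\epsilon\approx\epsilon'$ if $t_\epsilon^m$ and $t_{\epsilon'}^m$ lie in $V$ and agree in $Q$ for some integer $m>0$. This is an equivalence relation, and $w\gamma\approx w\delta$ for all $w\in\pi$. Each generator $u$ fixes $\gamma$ or $\delta$, so $wu\gamma\approx w\gamma$. Hence $w\gamma\approx\gamma$ for all $w\in\pi$.

As $\pi\cap V$ is finitely generated, there is an $m>0$ such that the image of $t_\gamma^m$ in $Q$ centralizes the image of $N_i\cap V$. The image of $t_\gamma^m$ is nontrivial, since $\{\gamma,\delta\}$ is a circuit. So $N_i\cap V\subset M$ by Lemma \ref{small} (i), and $[M]=[N_i]$ by Lemma \ref{surface} (ii).

This applies to every $N'$, and also to $\alpha^{-1}$. Thus $\alpha$ induces a bijection between the classes of fiber subgroups. Lemma \ref{slim} gives $n'=n$, and then $g'=g$.
\end{proof}

\section{Proofs of Theorems A and B}

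Let $2g+n\ge5$. We regard $G^+$ as a subgroup of $\Comm(G)$ and use the notation $\bar S$, $N=N_n$, $\bar G$ of \S2. If $(g,n)=(1,3)$ or $(2,1)$, let $\widetilde N\subset G^+$ be generated by $N$ and a lift of the hyperelliptic involution $\iota$ of $\bar S$. Recall that $\iota$ centralizes $\bar G$. In all other cases put $\widetilde N=N$.

The inductive step is the next proposition. For automorphisms of the whole of $N$ preserving the cuspidal subgroups, the corresponding result is the geometric Grothendieck conjecture of Hoshi-Mochizuki \cite[Theorem D]{HM1}.

\begin{prop}\label{relative}
Let $(g,n)\ne(0,5)$. Let $\beta:W\isom W'$ be an isomorphism of open subgroups of $G$ with $\beta(w)\in wN$ for all $w\in W$. Then $\beta$ is conjugation by an element of $\widetilde N$.
\end{prop}

\begin{proof}
\emph{Step 1. The action on trees.}
Let $\sigma$ be a nonempty multicurve on $\bar S$ and $v$ a vertex of $\cT_\sigma$. Choose $m>0$ with $\tau_v^m\in W$. Lemma \ref{vertex}, applied to $\beta(\tau_v^m)$, shows that $\beta(N_v\cap W)$ fixes a vertex $\beta v$. Using $\beta^{-1}$ and (T1), we see that $v\mapsto\beta v$ is bijective and that
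\[
\beta(N_v\cap W)=N_{\beta v}\cap W'.
\]
Taking $\sigma=\{c\}$ and intersecting the groups of two adjacent vertices, we deduce from (T1):
\begin{equation}\label{edges}
\beta(\la c\ra\cap W)\text{ is $N$-conjugate into }\la c\ra\text{, for every curve $c$ on $\bar S$.}
\end{equation}

\emph{Step 2. Four-holed spheres.}
Fix a pants decomposition $P$ of $\bar S$ without loops. Let $c\in P$ and $\sigma=P\setminus\{c\}$, which is nonempty. Let $Y$ be the four-holed sphere in $\bar S\setminus\sigma$, and $v$ a vertex of $\cT_\sigma$ belonging to $Y$. We claim that $\beta$ agrees with conjugation by an element of $\widetilde N$ on an open subgroup of $N_v$.

For any vertex $x$, let $D_x$ be the normalizer of $N_x$ in the preimage of $D_\sigma\subset\bar G$. Up to conjugacy, $D_x$ is generated by the twists about $\sigma$ and about the curves of $S$ disjoint from it, with the base point in the component of $x$. Indeed, that group normalizes $N_x$, contains it and surjects onto $D_\sigma$, so (T1) applies. By (G1), the image of $D_x$ in $\Aut(N_x)$ is therefore $\hG_{0,5}$, with $N_x=N_5$, if $x$ belongs to $Y$. Otherwise it is $\Inn(N_x)$. By Lemma \ref{surface} (i), the kernel of this action is the centralizer in $D_x$ of any open subgroup of $N_x$.

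Now $\beta(D_v\cap W)=D_{\beta v}\cap W'$. So $\beta$ induces an isomorphism between open subgroups of the two images, taking $[N_v]$ to $[N_{\beta v}]$. Hence $\beta v$ belongs to $Y$. After composing $\beta$ with an element of $N$, we may assume $\beta v=v$. We obtain $\beta_v\in\Comm(\hG_{0,5})$, which agrees with $\beta$ on an open subgroup of $N_5=N_v$ and induces the identity on $\hG_{0,4}$.

By Proposition \ref{fiber}, $\beta_v$ permutes the other four fiber classes by some $s\in\fS_4$. Lift $s$ to $y\in\hG_{0,[5]}$ and apply Proposition \ref{five} (i) to $\Inn(y)^{-1}\beta_v$. This shows that $\beta_v$ permutes the types of inertia groups by $s$. The image in $\hG_{0,4}^{\rm ab}$ of an open subgroup of an inertia group of type $\{i,j\}\subset\{1,2,3,4\}$ determines the partition of $\{1,2,3,4\}$ into $\{i,j\}$ and its complement. So $s$ preserves each of the three partitions, and is either trivial or a double transposition. If $s=1$, Proposition \ref{five} (ii) shows that $\beta_v$ is inner. The conjugating element lies in $N_5$, and the claim follows.

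Suppose that $s\ne1$. The inertia groups of type $\{j,5\}$ are the procyclic subgroups of $N_v$ attached to the hole $j$ of $Y$, and $s$ moves every hole. By \eqref{edges} and (T3), $s$ sends each hole which is a side of a curve of $\sigma$ to the other side of that curve. Thus $\bar S$ is obtained by gluing $Y$ to itself, so $\bar S=S_{1,2}$ or $S_{2,0}$, and $s$ is the permutation induced by $\iota$. Composing $\beta$ with a lift of $\iota$ which normalizes $N_v$ brings us back to the case $s=1$.

\smallskip
\emph{Step 3. Gluing.}
Consider the discrete Bass-Serre tree of $P$, contained in $\cT_P$. For an edge with ends $x,x'$, the group $\la N_x,N_{x'}\ra$ is one of the groups $N_v$ of Step 2. So a single element of $\widetilde N$ induces $\beta$ on open subgroups of both $N_x$ and $N_{x'}$. An open subgroup of $N_x$ has trivial centralizer in $\widetilde N$. This follows from (T1), because in the two exceptional cases $\iota$ exchanges the two pairs of pants of $P$. The tree is connected, so all its edges give the same element of $\widetilde N$. We may assume that this element is $1$.

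For $w\in W\cap\pi_1(\bar S)$, the map $\beta$ is now the identity on open subgroups of $N_x$ and of $wN_xw^{-1}$. So $w^{-1}\beta(w)=1$ by (T1). By density, $\beta$ is the identity on $W\cap N$. Then for every $w\in W$, the element $w^{-1}\beta(w)$ centralizes $W\cap N$, and it is trivial by Lemma \ref{slim}.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{fiber}, $(g',n')=(g,n)$. After composing with an element of $G^+$, we may assume that $\alpha$ fixes every $[N_i]$. We must show that $\alpha$ normalizes $G$ in $\Comm(G)$. For $(g,n)=(0,5)$, this is Proposition \ref{five} (iii). We argue by induction on $n$, treating genus zero first.

We claim that the induced element $\bar\alpha\in\Comm(\bar G)$ normalizes the image of $\bar G$. This is the induction hypothesis unless $(g,n)=(2,1)$ or $(1,3)$. In these two cases we use (G3), the genus zero case and Theorem \ref{hmm}. For $(2,1)$, the image of $\bar G$ is the normal subgroup $\hG_{0,[6]}$ of $\Comm(\bar G)=\fG_6$. For $(1,3)$, it is the stabilizer of $[N_5]$ in the normal subgroup $\hG_{0,[5]}$ of $\Comm(\bar G)=\fG_5$. Here $[N_5]$ is the class of the image of $N_1\subset G$, so $\bar\alpha$ fixes it. This proves the claim.

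Let $x\in G$. By the claim, there is $y\in G$ such that $y^{-1}\alpha x\alpha^{-1}\in\Comm(G)$ induces the identity of $\Comm(\bar G)$. Proposition \ref{relative} gives $\alpha x\alpha^{-1}\in y\widetilde N\subset G^+$. This element fixes every $[N_i]$, so it lies in $G$. The same argument applies to $\alpha^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $G=\hG_{0,n+1}$.

(i) The group $G$ is open in $\hB_n/\hC_n$. So the first assertion follows from Theorem B and Theorem \ref{hmm}. For the second we proceed as \cite{LM} does for discrete groups. The profinite pure braid group is open in $\hB_n$ and is isomorphic to $G\times\hC_n$. The elements with open centralizer are those of $\hC_n$. We obtain a split surjection
\[
\Comm(\hB_n)\longrightarrow\Comm(G)\times\Comm(\zh)=\fG_{n+1}\times\mathbb A_f^\times .
\]
Its kernel consists of the classes of the maps $(x,z)\mapsto(x,z+f(x))$, where $f\in\Hom(W,\zh)$ for some open $W\subset G$.

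(ii) The group $\bar U$ embeds in $\Comm(\bar U)=\fG_{n+1}$, so $\Aut(\bar U)$ is its normalizer there. The resulting map $\Out(\bar U)\to\gt$ has finite kernel, as $\bar U$ is open in $\hG_{0,[n+1]}$. The center of $U$ is $U\cap\hC_n$, which gives the map $\Out(U)\to\Out(\bar U)$.

The standard action of $\gt$ on $\hB_n$ is compatible with its action on $\hG_{0,[n+1]}$, and an open subgroup of $\gt$ stabilizes $U$. Hence $\Out(U)$ has open image in $\gt$, and its image in $\Out(\bar U)$ has finite index. Finally, the automorphisms of $U$ which are trivial on $\bar U$ are those of the form $u\mapsto uf(u)$. Since $\bar U$ is center-free, only the identity among them is inner.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $\alpha\in\Aut(G)$, where $G=\hG_{g,n}$. By Proposition \ref{fiber} we may assume that $\alpha$ fixes every $[N_i]$. We first check that $\alpha(N)=N$. The images of $\alpha^{\pm1}(N)$ in $\bar G$ are finite and normal, so they are trivial by Lemma \ref{slim} unless $(g,n)=(2,1)$. In that case the same reasoning in $\hG_{0,[6]}$ gives $\alpha(\widetilde N)=\widetilde N$. Here $\widetilde N$ is the profinite fundamental group of a sphere with six cone points of order two. It is generated by involutions, so $N$ is its only torsion-free subgroup of index two. Thus $\alpha$ always induces an automorphism $\bar\alpha$ of $\bar G$.

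Let $\gamma$ be a nonseparating curve on $S$, with image $c$ on $\bar S$. We claim that, after composing $\alpha$ with an inner automorphism, $\bar\alpha(\tau_c)=\tau_c^\lambda$ for some $\lambda\in\zh^\times$. By induction on $n$, only $\bar G=\hG_{1,2}$ and $\bar G=\hG_{2,0}$ need proof. The standard action of $\gt$ preserves each fiber subgroup and raises the first half twist to a power $\lambda\in\zh^\times$. The description of $\bar\alpha$ in the proof of Theorem B therefore gives the claim for $\hG_{1,2}$. For $\hG_{2,0}$ it gives $\bar\alpha(\tau_c)=\tau_c^\lambda$ or $\tau_c^\lambda\iota$. On $H_1(N,\Z_p)$, the action of $\bar\alpha(\tau_c)$ is conjugate to that of $\tau_c$, hence unipotent, while $\iota$ acts as $-1$. This excludes the second possibility.

We have $\tau_\gamma=\tau_v$ for a vertex $v$ of $\cT_{\{c\}}$. The element $t=\alpha(\tau_\gamma)^{1/\lambda}$ lifts $\tau_c$ and centralizes $\alpha(N_v)$. Since $N$ is transitive on the vertices, Lemma \ref{vertex} gives $\alpha(N_v)\subset xN_vx^{-1}$ for some $x\in N$. Then $t^{-1}x\tau_\gamma x^{-1}$ lies in $N$ and centralizes $\alpha(N_v)$. But the centralizer of $\alpha(N_v)$ in $N$ is $\alpha(Z_N(N_v))=1$. Hence $\alpha(\tau_\gamma)=x\tau_\gamma^\lambda x^{-1}$, which proves the first assertion. The others follow from Theorem \ref{boggi}, the congruence subgroup property and Theorem B.
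\end{proof}

\end{document}
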